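\documentclass{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist{leftmargin=*}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\twr}{\operatorname{twr}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{The exact tower height of Ramsey functions in polynomially bounded structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every polynomially bounded o-minimal expansion of the real field, the Ramsey function of a definable relation on points of $\RR^d$ is bounded by an exponential tower of height $d+2$, whatever the arity of the relation. This height is optimal for every $d$, and polynomial boundedness is necessary. The result answers a question of Bukh and Matou\v{s}ek in its full o-minimal generality, and applies in particular to globally subanalytic relations. The proof combines the strong Erd\H{o}s-Hajnal property of distal structures with a maximum principle for definable functions and a domination theorem for indiscernible sequences.
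\end{abstract}

\maketitle

\section{Introduction}

Put $\twr_1(x)=x$ and $\twr_{h+1}(x)=2^{\twr_h(x)}$. Let $E\subseteq(\RR^d)^k$ be a $k$-ary relation on points of $\RR^d$. A sequence $x_1,\dotsc,x_n$ is \emph{homogeneous} if $E(x_{i_1},\dotsc,x_{i_k})$ has the same truth value for all $i_1<\dotsb<i_k$. The \emph{Ramsey function} $R_E(n)$ is the least $N$ such that every sequence of $N$ points has a homogeneous subsequence with $n$ terms. For arbitrary $E$, Erd\H{o}s and Rado \cite{ER} proved that $R_E(n)\le\twr_k(Cn)$.

Definable relations behave better. The strong Erd\H{o}s-Hajnal property was established for semialgebraic relations by Alon et al.\ \cite{APPRS}, for closed relations in o-minimal structures by Basu \cite{Basu}, and for all relations in distal structures by Chernikov and Starchenko \cite{CS}. It saves one exponential. In the next two theorems the semialgebraic case is due to the first reference and the general case to the second. Throughout, $n\geq2$, and $C$ depends on the formula defining $E$ but not on its parameters.

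\begin{thm}[\cite{CFPSS}, \cite{CST}]\label{thm:arity}
If $k\ge2$ and $E$ is definable in an o-minimal expansion of the real field, then $R_E(n)\le\twr_{k-1}(n^C)$.
\end{thm}

On the line the arity stops mattering. Recall that an o-minimal expansion of the real field is \emph{polynomially bounded} if every definable function $\RR\to\RR$ is eventually bounded by a polynomial. Examples include the real field, $\RR_{\mathrm{an}}$, and the expansion of $\RR_{\mathrm{an}}$ by all real powers.

\begin{thm}[\cite{BM}, \cite{CST}]
If $d=1$ and $E$ is definable in a polynomially bounded o-minimal expansion of the real field, then $R_E(n)\le2^{2^{Cn}}$.
\end{thm}

In higher dimension the height has to grow with $d$.

\begin{thm}[\cite{EMRS}]\label{thm:lower}
For every $d\geq 1$ there is a semialgebraic relation $E$ of arity $d+3$ on $\RR^d$ with $R_E(n)\ge\twr_{d+2}(\Omega(n))$.
\end{thm}

Bukh and Matou\v{s}ek \cite{BM} asked for the largest possible growth of $R_E$ in dimension $d$. The existence of any bound on the height in terms of $d$ alone is recorded as open for $d\ge2$ by Adibelli and Tomon \cite{AT}, who bound the height for semialgebraic relations in terms of the degree instead. Our main result determines the height in every polynomially bounded structure.

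\begin{thm}\label{thm:main}
Let $\CR$ be a polynomially bounded o-minimal expansion of the real field, and let $\phi(x_1,\dotsc,x_k;z)$ be a formula with $|x_1|=\dotsb=|x_k|=d$. Then there is $C=C(\phi)$ such that every relation $E$ defined by an instance of $\phi$ satisfies
\[R_E(n)\le\twr_{d+2}(n^C)\quad\text{for all }n\ge2.\]
\end{thm}

An o-minimal expansion of the real field that is not polynomially bounded defines the exponential function \cite{Mi1}, and in $\RR_{\exp}$ arbitrarily large heights occur already for $d=1$ \cite{CST}. Together with Theorems~\ref{thm:arity} and~\ref{thm:lower}, this gives a dichotomy.

\begin{cor}
Let $\CR$ be an o-minimal expansion of the real field. For $d\ge1$ and $k\ge4$, let $h(d,k)$ be the least $h$ such that $R_E(n)\le\twr_h(n^{O(1)})$ for every definable $k$-ary relation $E$ on $\RR^d$. If $\CR$ is polynomially bounded, then $h(d,k)=\min\{k-1,d+2\}$. Otherwise $h(1,k)$ is unbounded.
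\end{cor}

We derive Theorem~\ref{thm:main} from a structural statement. Say that $E$ is \emph{semilinear of complexity $C$} on $x_1,\dotsc,x_n$ if there are $p_1,\dotsc,p_n\in\RR^C$ and a Boolean combination $\psi$ of at most $C$ affine inequalities such that $E(x_{i_1},\dotsc,x_{i_k})\leftrightarrow\psi(p_{i_1},\dotsc,p_{i_k})$ for all $i_1<\dotsb<i_k$.

\begin{thm}\label{thm:semilinear}
In the setting of Theorem~\ref{thm:main} there is $C=C(\phi)$ such that every sequence of at least $\twr_{d+1}(n^C)$ points has an $n$-term subsequence on which $E$ is semilinear of complexity $C$.
\end{thm}

\begin{rem}
We treat one coordinate at a time, and each coordinate costs one exponential. There are two tasks at each step: to make the orders of magnitude found so far indiscernible, and to find the order of magnitude carried by the next coordinate, if there is one. Each task can cost an exponential. The optimal height comes from performing both in the same descent.
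\end{rem}

\begin{rem}
The use of the preparation theorem for Ramsey bounds comes from \cite{CST}. Lemma~\ref{lem:endhom} is the argument of Jin and Tomon \cite{JT}, applied to end-homogeneous sequences in the sense of \cite{ER}. Theorem~\ref{thm:max} is modelled on the three circles theorem for Laurent series. Theorem~\ref{thm:dom} is a relative of the domination results of \cite{HHM} and \cite{Men}. Those use separated bases, while our proof compares the cofinalities of two cuts.
\end{rem}

Section~\ref{sec:prelim} fixes the setting. Sections~\ref{sec:max} and~\ref{sec:dom} contain the maximum principle and the domination theorem. In Section~\ref{sec:toric} we introduce toric sequences, which carry the induction. Section~\ref{sec:key} proves the inductive step, and Section~\ref{sec:end} completes the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Fix a polynomially bounded o-minimal expansion $\CR$ of the real field. We may assume that its language is countable. Let $\Lambda$ be the field of all $\lambda\in\RR$ for which $t\mapsto t^\lambda$ is definable on $(0,\infty)$. These functions are $\emptyset$-definable \cite{Mi2}, so $\Lambda$ is countable. For a tuple $t$ of $r$ positive elements and $\lambda\in\Lambda^r$, put $t^\lambda=\prod_j t_j^{\lambda_j}$. We use basic o-minimality, including definable choice, as in \cite{vdD}. Formulas have no parameters other than those displayed.

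We work in a nonprincipal ultrapower over $\NN$, and write $\KK$ for the ultrapower of $\CR$. We use transfer, overspill and \emph{saturation}: a countable family of internal sets with the finite intersection property has a common point. The word ``finite'' always means standard finite. Index sets $I,J,S,T$ are hyperfinite linear orders, and their subsets and the families indexed by them are internal. We write $T<S$ if all of $T$ precedes all of $S$. A proportion is \emph{positive} if it is not infinitesimal.

A \emph{model} is an elementary substructure of a large elementary extension of $\KK$, and $A\gen{b}$ is the definable closure of $A\cup b$. We write $a\lesssim b$ if $|a|\le n|b|$ for some $n\in\NN$, and $a\asymp b$ if $a\lesssim b\lesssim a$. We write $a\ll b$ if $b\ne0$ and $a/b$ is infinitesimal. Let $v$ be the natural valuation, so that $v(a)=v(b)$ if and only if $a\asymp b$. The value group $\Gamma(A)=v(A^\times)$ of a model $A$ is an ordered $\Lambda$-vector space.

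\subsection{Preparation}

\begin{fact}[\cite{DS}]\label{fact:prep}
Let $f(y;b)$ be $\emptyset$-definable, with $y$ a single variable. Its domain is a finite union of $\emptyset$-definable sets, on each of which $y\neq\theta(b)$ and
\[f(y;b)=c(b)\,|y-\theta(b)|^\lambda\,u(y,b),\qquad 1/2<u<2,\]
for some $\lambda\in\Lambda$ and $\emptyset$-definable functions $c,\theta,u$.
\end{fact}

\begin{cor}\label{cor:chambers}
Let $f(t;b)$ be $\emptyset$-definable, where $t$ ranges over $r$-tuples of positive elements. There are $n_0\in\NN$ and finitely many pairs $(\mu,\rho)$, with $\mu\in\Lambda^r\setminus\{0\}$ and $\rho(b)\ge0$ a $\emptyset$-definable function, with the following property.

For a given $b$, call a \emph{chamber} any set obtained by imposing, for each pair, either $t^\mu>n_0\rho(b)$ or $t^\mu<\rho(b)/n_0$. On every chamber $f$ has constant sign, and
\[ct^\lambda/n_0\le|f(t;b)|\le n_0ct^\lambda\]
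for some $c\ge0$ and $\lambda\in\Lambda^r$. For a fixed choice of inequalities, $c$ and $\lambda$ are $\emptyset$-definable functions of $b$, and $\lambda$ takes finitely many values.
\end{cor}

\begin{proof}
For $r=1$, take for $\rho$ the absolute values of the functions $\theta$ and of the endpoints of the fibres of the sets in Fact~\ref{fact:prep}. For $r>1$, apply this to $t_r$. Then apply the inductive hypothesis to the resulting functions $\rho$ and $c$ of $(t_1,\dotsc,t_{r-1};b)$, and to the indicator functions of the level sets of $\lambda$.
\end{proof}

The sets $\{t:t^\mu\asymp\rho(b)\}$ are the \emph{walls} of $f(\cdot\,;b)$.

\begin{lem}\label{lem:val}
Let $A$ be a model.
\begin{enumerate}
\item If $\Gamma(A\gen y)\ne\Gamma(A)$, then $v(y-z)\notin\Gamma(A)$ for some $z\in A$.
\end{enumerate}
Suppose now that $u>0$ and $v(u)\notin\Gamma(A)$. Let $h$ be an $A$-definable function with $h(u)\neq0$.
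\begin{enumerate}[resume]
\item We have $h(u)\asymp cu^\lambda$ for some $c\in A$ and a unique $\lambda\in\Lambda$, the \emph{exponent} of $h(u)$. In particular $\Gamma(A\gen u)=\Gamma(A)\oplus\Lambda v(u)$.
\item We have $uh'(u)\lesssim h(u)$, and $uh'(u)\asymp h(u)$ if the exponent is nonzero.
\item If $h(u)\notin A$, then $h(u)-z$ has nonzero exponent for some $z\in A$.
\item Every finite-dimensional $A$-subspace of $A\gen u$ has a basis with pairwise distinct exponents.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) follow from Fact~\ref{fact:prep}. All positive $u'\asymp u$ lie in one chamber of $h$ and in one chamber of $h'$. So (3) follows from the mean value theorem on $[u,nu]$, for large $n\in\NN$. In (4) we have $A\gen{h(u)}=A\gen u$ by exchange, and (1) applies.

For (5), divide the subspace $V$ by one of its nonzero elements, so that $1\in V$. Let $D=u\,d/du$. By induction on the dimension, $DV$ has a basis $Dh_1,\dotsc,Dh_m$ with distinct exponents, where $h_l\in V$. By (4) we may assume that each $h_l$ has nonzero exponent, and by (3) this is the exponent of $Dh_l$. Then $1,h_1,\dotsc,h_m$ is the required basis.
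\end{proof}

\subsection{Indiscernible sequences}

A sequence is \emph{$\Delta$-indiscernible} if every formula in $\Delta$ has a constant truth value on its increasing tuples. It is \emph{indiscernible} if this holds for all formulas. Since o-minimal theories are NIP, we have the following, by \cite[Section 3.4]{Sim} and compactness.

\begin{fact}\label{fact:shrink}
For every formula $\chi(a_1,\dotsc,a_k;b)$ there are $K\in\NN$ and a finite set of formulas $\Delta$ such that, for every $\Delta$-indiscernible sequence and every $b$, the index set is a union of $K$ intervals, on each of which $\chi(\cdot\,;b)$ is constant on increasing tuples.
\end{fact}

Let $(a_i)_{i\in\NN}$ be an indiscernible sequence in $\KK$. By Fact~\ref{fact:shrink}, each formula with parameters in $\KK$ is \emph{eventually} true or eventually false, meaning on all increasing tuples with large enough indices. The \emph{limit sequence} $(\alpha_j)_{j\ge1}$ is a sequence in an elementary extension whose increasing tuples satisfy exactly the eventually true formulas. It has two properties.
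\begin{itemize}
\item[(L)] If $\varphi(\alpha_1,\dotsc,\alpha_k)$ holds, where $\varphi$ has parameters in $\KK$, then $\varphi(a_{i_1},\dotsc,a_{i_{k-1}},\alpha_k)$ holds for all large $i_1<\dotsb<i_{k-1}$.
\item[(R)] For countable $B\subseteq\KK$ there are $a_2',\dotsc,a_k'$ in $\KK$ with
\[\tp(\alpha_1,a_2',\dotsc,a_k'/B)=\tp(\alpha_1,\dotsc,\alpha_k/B).\]
\end{itemize}
For (R), let $(a'_2,\dotsc,a'_k)$ realize the type of $(\alpha_2,\dotsc,\alpha_k)$ over $B$ and all the $a_i$.

Now let $(a_i)_{i\in J}$ be any sequence with $J$ infinite. An indiscernible subsequence $(a_{i_n})_{n\in\NN}$ is \emph{wide} in $J$ if every formula true of $(a_{i_1},\dotsc,a_{i_m})$ holds for a positive proportion of the increasing $m$-tuples from $J$.

Wide subsequences exist. Indeed, by Ramsey's theorem, for finite $\Delta$ a positive proportion of the increasing $m$-tuples are $\Delta$-indiscernible. So indiscernibility is consistent with all the formulas that fail only on an infinitesimal proportion of tuples, and saturation applies.

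\begin{lem}\label{lem:wide}
For all formulas $G(b)$ and $\chi(a_1,\dotsc,a_k;b)$ there is a formula $\Theta_{G,\chi}(a_1,\dotsc,a_m)$ with the following properties.
\begin{enumerate}
\item An indiscernible sequence satisfies $\Theta_{G,\chi}$ if $\chi(\cdot\,;b)$ is eventually true on it for some $b$ with $G(b)$.
\item If a wide subsequence of $J$ satisfies $\Theta_{G,\chi}$, then for every $l\in\NN$ there is $b$ with $G(b)$ such that, for a positive proportion of the increasing $l$-tuples from $J$, all increasing $k$-subtuples satisfy $\chi(\cdot\,;b)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $K$ from Fact~\ref{fact:shrink} and put $m=K(k+1)$. Let $\Theta_{G,\chi}$ say that there is $b$ with $G(b)$ such that $\chi(\cdot\,;b)$ holds on all increasing $k$-subtuples of $a_1,\dotsc,a_m$. Then (1) is clear.

For (2), let $b=B(a_1,\dotsc,a_m)$ be a $\emptyset$-definable choice of a witness. Extend the sequence to a densely ordered indiscernible one. One of the $K$ intervals for $b$ contains $k+1$ of the terms $a_1,\dotsc,a_m$. Hence, for some $j<m$, the formula $\chi(\cdot\,;b)$ holds on all increasing tuples between $a_j$ and $a_{j+1}$. Inserting $l$ terms there gives a formula in $m+l$ variables that is true of the sequence, and so holds on a positive proportion of tuples from $J$. Now fix $a_1,\dotsc,a_m$ by averaging.
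\end{proof}

\subsection{Two Ramsey-type results}

\begin{fact}[Strong Erd\H{o}s-Hajnal property, {\cite[Corollary 4.5]{CS}}]\label{fact:seh}
For every formula $\varphi(x_1,\dotsc,x_k)$ there is $\delta>0$ such that any finite sets $A_1,\dotsc,A_k$ have subsets $A_j'$ with $|A_j'|\ge\delta|A_j|$ on whose product $\varphi$ has a constant truth value.
\end{fact}

\begin{fact}[\cite{JT}]\label{fact:jt}
For all $k$ and $C$ there is $C'$ such that, if a $k$-ary relation is semilinear of complexity $C$ on a sequence of at least $2^{n^{C'}}$ terms, then the sequence has a homogeneous subsequence with $n$ terms.
\end{fact}

\section{A maximum principle}\label{sec:max}

In this section $A,A'\subseteq\KK$ are countable models. Let $f$ be an $A$-definable and $g$ an $A'$-definable function of $r$ positive variables. Let $P(t)=\sum_\lambda c_\lambda t^\lambda$ be a finite sum with arbitrary coefficients in $\KK$, and put
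\[w=g-f+P.\]
The function $w$ can have walls in a region where neither $A$ nor $A'$ defines any. We show that $\log|w|$ is convex across such walls.

\begin{lem}\label{lem:max}
Let $r=1$ and $u>0$, with $v(u)\notin\Gamma(A)\cup\Gamma(A')$. Let $c\ne0$ and $\lambda\in\Lambda$, and let $N_0$ be positive infinite. It is impossible that
\[w(t)\asymp ct^\lambda\ \text{ for }u/N_0<t\ll u,\qquad w(t)\ll ct^\lambda\ \text{ for }u\ll t<uN_0.\]
The same holds with the two ranges exchanged.
\end{lem}

\begin{proof}
The substitution $t\mapsto1/t$ exchanges the ranges. Suppose that the displayed situation occurs. Dividing by $t^\lambda$, we may assume that $\lambda=0$ and $c>0$. The idea is to move $u$ and differentiate, which reduces the question to linear algebra.

Define $g$ using a tuple $b'$ from $A'$ that is independent with respect to definable closure. Let $\beta$ consist of $b'$ and the coefficients of $P$, and write $g+P=G(\cdot\,;\beta)$ with $G$ a $\emptyset$-definable function. The partial derivatives $\partial G/\partial\beta_j(\cdot\,;\beta)$ do not involve the coefficients of $P$, so they are $A'$-definable.

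Let $B$ be a countable model containing all these data. Choose a positive infinite $N$ with $|v(N)|$ smaller than every positive element of $\Gamma(B)$. For suitable $n_0\in\NN$, rational $\delta>0$ and distinct $q_1,\dotsc,q_m\in\Lambda$, the triple $(\beta,c,u)$ satisfies the following.
\begin{enumerate}[(i)]
\item $G$ is $C^1$ near $(t,\beta)$ for all $t\in(u/N,uN)$.
\item On this interval, the span of the functions $\partial G/\partial\beta_j(\cdot\,;\beta)$ has a basis $e_1,\dotsc,e_m$ with $t^{q_l}/n_0\le|e_l(t)|\le n_0t^{q_l}$.
\item We have $c/n_0\le|G(t;\beta)-f(t)|\le n_0c$ for $u/N<t<u/n_0$, and $|G(t;\beta)-f(t)|\le n_0c\,(u/t)^\delta$ for $n_0u<t<uN$.
\end{enumerate}
Indeed, all points of $(u/N,uN)$ have the same type as $u$ over $A'$, and $(u,b')$ is independent. This gives (i), and (ii) follows from Lemma~\ref{lem:val}(5). Each of the two intervals in (iii) lies in a chamber of $w$. On the second one $w\asymp c't^{q}$ with $c'\in B$. Here either $c'u^q\asymp c$ and $q<0$, or $|c'|u^q/c$ is smaller than every power of $1/N$. This gives (iii).

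Conditions (i)--(iii) are first-order over $A_1=A\gen N$, and $v(u)\notin\Gamma(A_1)$. By definable choice there are $A_1$-definable functions $\beta(\cdot)$ and $c(\cdot)>0$ such that $(\beta(u),c(u),u)$ satisfies them. Every positive $u'\asymp u$ has the same type as $u$ over $A_1$. So $(\beta(u'),c(u'),u')$ also satisfies them, and $\beta$ is $C^1$ near $u'$. From now on $c$ denotes $c(u)$, so $c(u')\asymp c$. Put
\[W(t,u')=G(t;\beta(u'))-f(t),\qquad D(t,u')=u'\,\frac{\partial W}{\partial u'}(t,u').\]

We claim that $D(t,u')\ll c$ whenever $t\asymp u'\asymp u$. Fix $u'$. By the chain rule and (ii), $D(t,u')=\sum_l d_le_l(t)$ with $d_l\in\KK$. Choose a positive infinite $N'$ with $|v(N')|$ smaller than every positive value of a countable model containing $A_1$, $u'$ and the $d_l$. Put $t_-=u'/N'$ and $t_+=u'N'$. Then $v(u')\notin\Gamma(A_1\gen{t_\pm})$, so Lemma~\ref{lem:val}(3) and (iii) give
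\[D(t_-,u')\lesssim W(t_-,u')\lesssim c,\qquad D(t_+,u')\lesssim W(t_+,u')\ll c.\]
At $t_\pm$ the nonzero terms $d_le_l$ have distinct valuations. So each term is $\lesssim c$ at $t_-$ and $\ll c$ at $t_+$. For $t\asymp u'$, the bound at $t_+$ shows that the terms with $q_l\ge0$ are $\ll c$, and the bound at $t_-$ shows the same for the terms with $q_l<0$. This proves the claim.

By the mean value theorem, the numbers $W(u,u')/c$ for $u'\asymp u$ are infinitely close to one another. By Corollary~\ref{cor:chambers}, $c(u')/c$ is within a fixed finite factor of $(u'/u)^q$ for some $q\in\Lambda$. For large $n\in\NN$, condition (iii) at $u'=nu$ shows that $|W(u,nu)|/c$ is within a fixed finite factor of $n^q$. Hence $q=0$ and $W(u,u)\asymp c$. But (iii) at $u'=u/n$ now gives $|W(u,u/n)|/c=O(n^{-\delta})$, which is a contradiction for large $n$.
\end{proof}

\begin{thm}\label{thm:max}
Let $\sigma,\tau$ lie on no wall of $w$. Assume that for every $\mu\in\Lambda^r\setminus\{0\}$, the closed interval between $v(\sigma^\mu)$ and $v(\tau^\mu)$ is disjoint from $\Gamma(A)\cup\Gamma(A')$. If $w\asymp ct^\lambda$ on the chamber of $\sigma$, then $c\tau^\lambda\lesssim w(\tau)$.
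\end{thm}

\begin{proof}
We may assume that $c\neq0$. Use the coordinates $X=\log t\in\KK^r$. Each nonempty wall consists of the points at finite distance from a hyperplane with a standard normal vector. Choose one such hyperplane for each distinct wall. On each chamber, $\log|w|$ is either $-\infty$, or within a finite error of an affine function with standard linear part.

Let $O$ be the set of $X=\log t$ such that $v(t^\mu)\notin\Gamma(A)\cup\Gamma(A')$ for all $\mu\ne0$. It contains the segment from $\log\sigma$ to $\log\tau$. By saturation it contains the $N$-neighbourhood of this segment for some infinite $N$. We take $N$ much smaller than the distances from the endpoints to the hyperplanes.

Translate the segment by a vector of length less than $N/2$, so that it stays at distance at least $\sqrt N$ from the intersection of any two hyperplanes. All but an infinitesimal proportion of such vectors will do. The new segment leads from the chamber of $\sigma$ to that of $\tau$. Each point where it crosses a hyperplane is infinitely far from the other hyperplanes.

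Consider a crossing of a hyperplane $H$ at a point $X_0$. Let $\ell^-$ and $\ell^+$ be the affine functions before and after the crossing, and suppose inductively that $\ell^-\ne-\infty$. Choose a coordinate, say $t_r$, that occurs in the equation of $H$. Let $X=\log t\in H$ be within a sufficiently small infinite distance of $X_0$. Since $X\in O$, Lemma~\ref{lem:val}(2) shows that $v(t_r)$ is not in the value group of $A\gen{t_1,\dotsc,t_{r-1}}$ or of $A'\gen{t_1,\dotsc,t_{r-1}}$. So Lemma~\ref{lem:max} applies on the coordinate line through $X$.

It shows that $\ell^+\ne-\infty$, that $\ell^+(X)-\ell^-(X)$ is finite, and that $\ell^+-\ell^-$ is nondecreasing along this line in the direction of the crossing. As this holds for all such $X$, the function $\ell^+-\ell^-$ is, up to a finite error, a nonnegative multiple of the signed distance from $H$. The point $\log\tau$ lies on the far side of $H$. Therefore $\ell^+(\log\tau)\ge\ell^-(\log\tau)-O(1)$. Combining these inequalities over the finitely many crossings proves the theorem.
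\end{proof}

\section{Domination for indiscernible sequences}\label{sec:dom}

An element $y\notin A$ is \emph{immediate} over a model $A$ if for every $z\in A$ there is $z'\in A$ with $y-z'\ll y-z$. This depends only on the cut of $y$ over $A$. It holds whenever $y\notin A$, $\RR\subseteq A$ and $\Gamma(A\gen y)=\Gamma(A)$.

If $y-z'\ll y-z$, then $z$ and $2z'-z$ lie on opposite sides of $y$, at comparable distances. So the two sides of an immediate cut have the same cofinality. We call the cut \emph{countable} if this cofinality is countable. Equivalently, some countable subset of $A$ approximates $y$ at least as well as any element of $A$ does.

\begin{lem}\label{lem:imm}
Let $y$ be immediate over $A$, and suppose that its cut is not realized in a model $E\supseteq A$. If $v(u)\notin\Gamma(E)$, then the cut is not realized in $E\gen u$.
\end{lem}

\begin{proof}
No element of $E$ is closer to the cut than all elements of $A$, so every realization of the cut is immediate over $E$. On the other hand, for $h\in E\gen u\setminus E$, Lemma~\ref{lem:val}(4) gives $z\in E$ with $v(h-z)\notin\Gamma(E)$. Hence $h$ is not immediate over $E$.
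\end{proof}

\begin{thm}\label{thm:dom}
Let $a_i=(t_i,x_i)$, $i\in\NN$, be an indiscernible sequence in $\KK$, where $t_i$ is an $r$-tuple of positive elements and $v(t_i^\lambda)$ is strictly monotone in $i$ for every $\lambda\in\Lambda^r\setminus\{0\}$. Let $\alpha_j=(\tau_j,\eta_j)$ be its limit sequence, and assume that $\Gamma(\KK\gen{\alpha_1})=\Gamma(\KK\gen{\tau_1})$. Then for every $k$,
\[\tp(\tau_1,\dotsc,\tau_k/\KK)\cup\bigcup_{j\le k}\tp(\alpha_j/\KK)\vdash\tp(\alpha_1,\dotsc,\alpha_k/\KK).\]
\end{thm}

\begin{proof}
First note that for $\lambda\ne0$,
\begin{equation}\label{eq:indep}
v(\tau_j^\lambda)\notin\Gamma\bigl(\KK\gen{\alpha_l:l\ne j}\bigr).
\end{equation}
Otherwise a formula witnessing this would be eventually true, and by varying only the $j$-th index we would get two equal values $v(t_i^\lambda)$.

For $\mathbf m=(m_1,\dotsc,m_k)$, let $E_{\mathbf m}$ be the model generated over $\KK$ by $\tau_1,\dotsc,\tau_k$ and the first $m_j$ coordinates of each $\eta_j$. Call $\mathbf m$ \emph{determined} if the type of these generators over $\KK$ follows from $\tp(\tau_1,\dotsc,\tau_k/\KK)$ and the types of the $k$ truncated tuples $\alpha_j$.

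Suppose that $m_j>0$ and that $\mathbf m-\mathbf e_j$ is determined, where $\mathbf e_j$ is the $j$-th unit vector. Let $y_j$ be the $m_j$-th coordinate of $\eta_j$. Let $D_j$ be generated over $\KK$ by $\tau_j$ and the earlier coordinates of $\eta_j$. By o-minimality, $\mathbf m$ is determined if and only if either $y_j\in D_j$, or the cut of $y_j$ over $D_j$ is not realized in $E_{\mathbf m-\mathbf e_j}$.

Suppose the theorem fails, and take a minimal $\mathbf m$ that is not determined. For every $j$ with $m_j>0$, the element $y_j$ is then immediate over $D_j$, and its cut is realized in $E_{\mathbf m-\mathbf e_j}$. Let $p$ be the first and $q$ the last such $j$. By \eqref{eq:indep} and Lemma~\ref{lem:imm}, the tuples $\tau_l$ with $l<p$ or $l>q$ are not needed to realize these cuts. In particular $p<q$.

The cut of $y_q$ over $D_q$ is thus realized by an element $e$ definable from $D_q$ and $\alpha_p,\dotsc,\alpha_{q-1}$. We have $|y_q-e|<|y_q-z|$ for every $z\in D_q$. In the definition of $e$, replace $\alpha_p,\dotsc,\alpha_{q-1}$ by terms of $(a_i)$. This produces countably many elements of $D_q$, and by (L), for every $z\in D_q$ one of them is closer to $y_q$ than $z$ is. So this cut is countable.

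The cut of $y_p$ over $D_p$ is realized by an element definable from $D_p$ and $\alpha_{p+1},\dotsc,\alpha_q$. Given countably many $z\in D_p$, apply (R) over all the parameters involved. This gives one element of $D_p$ that is closer to $y_p$ than all of them. So this cut is not countable.

Finally, let $E=E_{\mathbf m-\mathbf e_p-\mathbf e_q}$. Both $\mathbf m-\mathbf e_p$ and $\mathbf m-\mathbf e_q$ are determined, so neither cut is realized in $E$. Each therefore extends uniquely to $E$, with the same cofinalities. The cut of $y_p$ is realized in $E\gen{y_q}$. By the monotonicity theorem, an $E$-definable strictly monotone bijection of intervals carries one cut to the other. This is impossible, as exactly one of them is countable.
\end{proof}

\section{Toric sequences}\label{sec:toric}

\subsection{Definition and first properties}

\begin{defn}
A \emph{marking} on $I$ is a sequence $(t_i)_{i\in I}$ of $r$-tuples of positive elements of $\KK$, for some $r\ge0$, such that $v(t_i^\lambda)$ is strictly monotone in $i$ for every $\lambda\in\Lambda^r\setminus\{0\}$.

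A sequence $(x_i)_{i\in I}$ is \emph{toric} for this marking if for every $\emptyset$-definable function $f(t,x;b)$ there is a $\KK$-definable map $F$ such that, for every $b$,
\[f(t_i,x_i;b)\asymp f(t_i,F(t_i);b)\quad\text{for all but finitely many }i\in I.\]
\end{defn}

By overspill, the number of exceptions and the implied constants are bounded independently of $b$. One map $F$ can serve finitely many functions $f$, since they can be coded into one. Subsequences of toric sequences are toric. A wall contains at most one term of a marking.

\begin{lem}\label{lem:newvalue}
Let $(x_i)_{i\in I}$ be toric for $(t_i)$, let $y_i\in\KK$, and let $z(t,x)$ be $\KK$-definable. Suppose that $y_i-z(t_i,x_i)=\epsilon u_i$ with a fixed sign $\epsilon$, where $(t_i,u_i)$ is a marking. Then $(x_i,y_i)$ is toric for this marking.
\end{lem}

\begin{proof}
Given $f(t,u,x,y;b)$, substitute $z(t,x)+\epsilon u$ for $y$, and apply Corollary~\ref{cor:chambers} in the single variable $u$. Choose $F$ for the resulting functions $\rho$ and $c$ of $(t,x;b)$, and for the indicator functions of the level sets of the exponents.

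Fix $b$. For all but finitely many $i$ we have $\rho(t_i,x_i;b)\asymp\rho(t_i,F(t_i);b)$, and this has the order of magnitude of one of finitely many expressions $c't_i^\lambda$. As $(t_i,u_i)$ is a marking, apart from finitely many more $i$ the element $u_i$ lies on no wall and satisfies the same chamber inequalities for $x_i$ as for $F(t_i)$. So the map $(t,u)\mapsto\bigl(F(t),z(t,F(t))+\epsilon u\bigr)$ works for $f$.
\end{proof}

\subsection{Indiscernible extensions}

In the next two lemmas $(x_i)_{i\in I}$ is toric for $(t_i)$, the $y_i$ are elements of $\KK$, and $a_i=(t_i,x_i,y_i)$.

\begin{lem}\label{lem:dichotomy}
Let $(a_{i_n})_{n\in\NN}$ be an indiscernible subsequence, with limit sequence $(\alpha_j)$. Write $\tau_j$ for the $t$-part of $\alpha_j$. Then one of the following holds.
\begin{enumerate}[(a)]
\item $\Gamma(\KK\gen{\alpha_1})=\Gamma(\KK\gen{\tau_1})$.
\item There is a $\KK$-definable function $z(t,x)$ such that, for every $\lambda\in\Lambda^r$, the values of $(y-z)/t^\lambda$ at $\alpha_1$ and $\alpha_2$ are nonzero and have different valuations.
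\end{enumerate}
\end{lem}

\begin{proof}
Since $(x_i)$ is toric, the $x$-part of $\alpha_1$ adds no values to $\KK\gen{\tau_1}$. So if (a) fails, Lemma~\ref{lem:val}(1) gives $z$ such that the valuation of $y-z$ at $\alpha_1$ is not in $\Gamma(\KK\gen{\tau_1})$. If the two valuations in (b) were equal for some $\lambda$, then by (L) they would lie in $\Gamma(\KK)$, a contradiction.
\end{proof}

\begin{lem}\label{lem:indisc}
Suppose that $I$ is infinite and $(a_i)_{i\in I}$ is indiscernible. Then $(x_i,y_i)$ is toric, for some marking, on a subset of size at least $|I|^{1/2}$.
\end{lem}

\begin{proof}
Let $i_n$ be the index of rank $\lfloor(1-\frac1{n+2})|I|\rfloor$, and let $(\alpha_j)$ be the limit sequence of $(a_{i_n})$. By Fact~\ref{fact:shrink}, a formula over $\KK$ that is true of the limit sequence holds on all increasing tuples from some interval containing almost all $i_n$. Such an interval has positive proportion in $I$. By saturation, any countably many such formulas hold throughout one interval of size at least $|I|^{1/2}$.

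In case (b) of Lemma~\ref{lem:dichotomy} we get such an interval on which $y-z$ has constant sign and $(t,|y-z|)$ is a marking. Lemma~\ref{lem:newvalue} then applies.

Assume (a), and fix a $\emptyset$-definable $f(a;b)$. It suffices to find a $\KK$-definable $F$ and $K\in\NN$ such that there is no $b$ for which $|f(\alpha_j;b)|$ and $|f(\tau_j,F(\tau_j);b)|$ differ by a factor greater than $K$ for all $j\le K$. Suppose there are none. Every formula in $\tp(\alpha_1/\KK)$ is satisfied by some $(\tau_1,F(\tau_1))$. So by compactness there are $b$ and realizations $\alpha_j'$ of $\tp(\alpha_1/\KK)$ with $t$-parts $\tau_j$ such that
\[f(\alpha_j;b)\not\asymp f(\alpha_j';b)\quad\text{for all }j.\]
By Theorem~\ref{thm:dom}, every sequence obtained by choosing either $\alpha_j$ or $\alpha_j'$ for each $j$ is indiscernible. By Fact~\ref{fact:shrink}, no formula can then hold for $\alpha_j$ and fail for $\alpha_j'$ for infinitely many $j$. In particular, for all $c\ge0$, $\lambda\in\Lambda^r$ and $n\in\NN$, only finitely many $j$ satisfy
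\[c\tau_j^\lambda/n\le|f(\alpha_j;b)|\le nc\tau_j^\lambda.\]

Hence for every finite $Q\subseteq\Lambda^r$ and every $n$ there are arbitrarily many $j$ for which the numbers $|f(\alpha_j;b)|/\tau_j^\lambda$ are nonzero and differ pairwise by a factor at least $n$, for each $\lambda\in Q$. The existence of a parameter $b$ doing this for a given number of terms is expressed by a formula, so it also holds for $(a_{i_n})$. By saturation there is $b'$ in $\KK$ such that, for every $\lambda$, the elements $f(a_{i_n};b')/t_{i_n}^\lambda$ are nonzero and have pairwise distinct valuations. Then $v(f(\alpha_1;b'))\notin\Gamma(\KK\gen{\tau_1})$, contradicting (a).
\end{proof}

\subsection{The maximum principle along a toric sequence}

Let $(x_i)_{i\in I}$ be toric for $(t_i)$. Let $\CZ$ be a finite set of $\emptyset$-definable functions $z(t,x;b)$, and let $Q\subseteq\Lambda^r$ be finite. Choose one map $F$ for all the functions
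\begin{equation}\label{eq:w}
w=z(t,x;b)-z'(t,x;b')+\sum_{\lambda\in Q}c_\lambda t^\lambda\qquad(z,z'\in\CZ),
\end{equation}
with $b,b'$ and the $c_\lambda$ as parameters. Let $A_0\subseteq\KK$ be a countable model over which $F$ is definable.

Enumerate the triples $(\rho,\mu,n)$, where $\rho(b)$ is an $A_0$-definable function, $\mu\in\Lambda^r\setminus\{0\}$ and $n\ge1$. An interval $J\subseteq I$ is \emph{$\nu$-regular for $b$} if, for each of the first $\nu$ triples, either $t_i^\mu>n|\rho(b)|$ for all $i\in J$, or $t_i^\mu<|\rho(b)|/n$ for all $i\in J$. It is \emph{regular for $b$} if this holds for all $\nu\in\NN$.

By saturation we extend the sequence of conditions internally. Then $\nu$-regularity is an internal notion for every hyperinteger $\nu$, and it implies regularity when $\nu$ is infinite. For $\nu\in\NN$ and any $b$, all but finitely many points of $I$ are covered by finitely many $\nu$-regular intervals, whose number is bounded in terms of $\nu$.

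\begin{prop}\label{prop:max}
Let $J$ be regular for both $b$ and $b'$, let $w$ be as in \eqref{eq:w}, and let $c\ne0$. If $w(t_i,x_i)\asymp ct_i^\lambda$ for infinitely many $i\in J$, then $ct_i^\lambda\lesssim w(t_i,x_i)$ for all but finitely many $i\in J$.
\end{prop}

\begin{proof}
Put $\bar w(t)=w(t,F(t))$. After discarding finitely many $i$, we have $w(t_i,x_i)\asymp\bar w(t_i)$, and $t_i$ lies on no wall of $\bar w$. Two of the indices in the hypothesis give points in the same chamber. Since $(t_i)$ is a marking, this forces $\bar w\asymp ct^\lambda$ on that chamber. Now apply Theorem~\ref{thm:max} with $A=A_0\gen{b'}$ and $A'=A_0\gen{b}$.
\end{proof}

\subsection{End-homogeneous markings}

\begin{lem}\label{lem:endhom}
Let $\Delta$ be a finite set of formulas whose variables are grouped in $r$-tuples. There are a finite $\Lambda_0\subseteq\Lambda^r$ and a real $\varepsilon>0$ with the following property. Let $(t_i)_{i\le L}$ be a marking with $L$ infinite. Suppose that for $\mu\in\Lambda_0$ and $i<i'<i''$, the truth value of
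\begin{equation}\label{eq:triple}
t_i^\mu\,t_{i''}^\mu\ge t_{i'}^{2\mu}
\end{equation}
does not depend on $i''$. Then some subsequence with at least $L^\varepsilon$ terms is $\Delta$-indiscernible.
\end{lem}

\begin{proof}
Put $\ell_\mu(i)=\log t_i^\mu$. Apply Corollary~\ref{cor:chambers} to indicator functions. We get finitely many sums $\ell_{\mu_1}(i_1)+\dotsb+\ell_{\mu_k}(i_k)$, with not all $\mu_j$ zero, whose signs determine the formulas in $\Delta$ whenever the sums are infinite. Let $\Lambda_0$ consist of the nonzero $\mu_j$. We pass to subsequences a bounded number of times, each time losing at most a fixed power. We use Theorem~\ref{thm:arity} for binary semialgebraic relations in the numbers $\ell_\mu(i)$.

The truth value of \eqref{eq:triple} is its value at $i''=L$, so we can make it constant. For each $\mu\in\Lambda_0$ we then have either $|\ell_\mu(i'')-\ell_\mu(i')|\ge|\ell_\mu(i')-\ell_\mu(i)|$ for all triples, or the opposite inequality for all triples. Subtract the first or the last value, respectively, and discard the two end terms. This gives $\ell_\mu=c_\mu+e_\mu$, where $c_\mu$ is a constant and $e_\mu$ is infinite and of constant sign. Moreover, $|e_\mu|$ at least doubles at every step or at least halves at every step. By thinning we make this ratio greater than $4k^2$.

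Each of our sums is now a constant plus at most $k$ terms $e_{\mu_j}(i_j)$. For every ordered pair of summands, make it independent of the indices whether the first is at least $2k$ times the second in absolute value. Two summands cannot always be within a factor $2k$ of each other, since moving one index changes their ratio by more than $4k^2$. So one fixed summand dominates, and the sum is infinite and of constant sign.
\end{proof}

\section{Adding one coordinate}\label{sec:key}

\begin{thm}\label{thm:key}
Let $M$ be an infinite hyperinteger, and suppose that $|I|\ge2^{M^C}$ for every $C\in\NN$. Let $(x_i)_{i\in I}$ be toric, and let $y_i\in\KK$. Then $(x_i,y_i)$ is toric, for some marking, on a subset of $I$ of size at least $M$.
\end{thm}

The proof occupies this section. Suppose the conclusion fails. Let $(t_i)$ be the marking for $(x_i)$ and put $a_i=(t_i,x_i,y_i)$. We view functions of $(t,x,y)$ as functions on $I$. Call a number \emph{long} if it exceeds $M^C$ for all $C\in\NN$. By overspill, fix a long $L$ such that $2^{L^C}\le|I|$ for all $C\in\NN$.

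We shall find places where $y$ splits into two branches, separated by a multiple of a monomial $t^\lambda$ from a finite list. A chain of such places produces another one with a strictly smaller $\lambda$, and this cannot go on forever.

\subsection{Two consequences of the assumption}

\begin{claim}\label{claim:pieces}
For every $\emptyset$-definable $z(t,x;b)$ there are a finite $Q_z\subseteq\Lambda^r$ and $C\in\NN$ with the following property. For every $b$, the set $I$ can be partitioned into at most $M^C$ \emph{pieces}, on each of which
\[|y-z-ct^\lambda|\le M^{-2}|c|\,t^\lambda\]
for some $\lambda\in Q_z$ and $c\in\KK$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:newvalue}, for no $b$ is there a set of size $M$ on which $y-z$ has constant sign and $(t,|y-z|)$ is a marking. By saturation there are a finite $Q_z\ni0$ and $n\in\NN$ for which the following is already impossible: on a set of size $M$, the function $y-z$ has constant nonzero sign, and each $|y-z|/t^\lambda$ with $\lambda\in Q_z$ is monotone and changes by a factor at least $n$ at every step.

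Fix $b$. Choose a maximal set $D$ of indices with $y\ne z$ on which, for each $\lambda\in Q_z$, the values of $|y-z|/t^\lambda$ differ pairwise by a factor at least $2$. Applying the Erd\H{o}s-Szekeres theorem $|Q_z|$ times and thinning, we get $|D|\le M^{C_0}$, with $C_0\in\NN$ independent of $b$. By maximality, wherever $y\ne z$, some $|y-z|/t^\lambda$ is within a factor $2$ of its value at a point of $D$. Subdivide each of these ranges of values into $O(M^2)$ short intervals, separate the two signs, and add the piece on which $y=z$.
\end{proof}

Say that two indices are \emph{separated by $(z,b)$} if $y\neq z$ at both and, for every $\lambda\in Q_z$, the values of $|y-z|/t^\lambda$ at them differ by a factor greater than $4$.

By Lemma~\ref{lem:indisc}, $(a_i)$ has no indiscernible subsequence of size $M^2$. So by saturation, after adding dummy variables, we can fix $k$ and a finite set $\Delta_0$ of $k$-ary formulas such that
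\begin{equation}\label{eq:noindisc}
(a_i)_{i\in I}\text{ has no }\Delta_0\text{-indiscernible subsequence of size }M^3.
\end{equation}

\subsection{Combs}

Let $\Delta$ be a finite set of formulas in the $t$-variables. A \emph{$\Delta$-comb} is a sequence of nonempty \emph{blocks} $T_1<\dotsb<T_l$ in $I$, all of the same size, such that $l\le L$ is long and $(t_i)$ is $\Delta$-indiscernible on every \emph{transversal}, that is, on every choice of one index from each block.

\begin{claim}\label{claim:cover}
There are a finite set $\Delta$ and a finite set $\CZ$ of $\emptyset$-definable functions $z(t,x;b)$ with the following property. For the union $J$ of any $\Delta$-comb and any $m\in\NN$, there are $z\in\CZ$ and $b$ such that a positive proportion of the $m$-element subsets of $J$ are pairwise separated by $(z,b)$.
\end{claim}

\begin{proof}
Consider any indiscernible subsequence $(a_{i_n})_{n\in\NN}$, and apply Lemma~\ref{lem:dichotomy}.

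In case (b) there are $z$ and $b$ such that separation by $(z,b)$ is eventually true. Let $\chi$ express this separation, and let $G$ be trivially true. Call $(G,\chi)$ a pair of the first kind.

In case (a), Theorem~\ref{thm:dom} and compactness give a parameter $b$ and an eventually true formula
\[\chi(a_1,\dotsc,a_k;b)=\xi(t_1,\dotsc,t_k;b)\wedge\bigwedge_{j\le k}\theta(a_j;b)\]
such that every formula of $\Delta_0$ is constant on the set defined by $\chi(\cdot\,;b)$. Let $G(b)$ express this constancy. Call $(G,\chi)$ a pair of the second kind.

In both cases the subsequence satisfies the formula $\Theta_{G,\chi}$ of Lemma~\ref{lem:wide}. By saturation, finitely many pairs $(G,\chi)$ suffice for all indiscernible subsequences. Let $\CZ$ consist of the functions $z$ in those of the first kind. Choose $\Delta$ and $K$ by Fact~\ref{fact:shrink} for all the formulas $\xi$ in those of the second kind.

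Let $J$ be the union of a $\Delta$-comb, and take a wide subsequence in $J$. It satisfies one of our formulas $\Theta_{G,\chi}$. If the pair is of the first kind, we are done by Lemma~\ref{lem:wide}.

Suppose it is of the second kind. There is $b$ with $G(b)$ such that, for a positive proportion of the increasing $Kk$-tuples from $J$, all $k$-subtuples satisfy $\chi(\cdot\,;b)$. Only an infinitesimal proportion of tuples meet a block twice. So by averaging, the same holds for the tuples from some transversal.

This transversal is a union of $K$ intervals on each of which $\xi(\cdot\,;b)$ is constant, and every $Kk$-tuple has $k$ entries in one of them. Hence there is an interval on which $\xi(\cdot\,;b)$ is true, and whose points satisfying $\theta(\cdot\,;b)$ form a positive proportion of the transversal. By $G(b)$ these points are $\Delta_0$-indiscernible. This contradicts \eqref{eq:noindisc}.
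\end{proof}

Fix these $\Delta$ and $\CZ$. From now on a comb means a $\Delta$-comb.

\begin{claim}\label{claim:build}
Let $C\in\NN$. Suppose that an internal rule assigns to every $J\subseteq I$ with $|J|\ge2^{L^{C+1}}$ two subsets $T(J)<S(J)$ of $J$, each of size at least $2^{-L^C}|J|$. Then there is $C'\in\NN$ such that every $J$ with $|J|\ge2^{L^{C'+1}}$ contains a comb with blocks of size at least $L\,2^{-L^{C'}}|J|$. Moreover, for each block there is $J_0$ such that the block lies in $T(J_0)$ and all later blocks lie in $S(J_0)$.
\end{claim}

\begin{proof}
Take $\Lambda_0$ and $\varepsilon$ for $\Delta$ from Lemma~\ref{lem:endhom}. Put $S_0=J$. For $s=1,\dotsc,L$, let $T_s=T(S_{s-1})$ and $S_s=S(S_{s-1})$. Before proceeding to $s+1$, for every $s_0<s$ and $\mu\in\Lambda_0$, use Fact~\ref{fact:seh} to shrink $T_{s_0}$, $T_s$ and $S_s$ so that \eqref{eq:triple} is constant on $T_{s_0}\times T_s\times S_s$.

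At the end, use Fact~\ref{fact:seh} again to make every formula of $\Delta$ constant on every product of distinct blocks taken in increasing order. There are $L^{O(1)}$ operations in total, and each keeps a proportion at least $2^{-L^C}$. So if $C'$ is large enough, the construction can be carried out and all blocks have the required size. Shrink them to a common size.

Any transversal satisfies the hypothesis of Lemma~\ref{lem:endhom}. So it is $\Delta$-indiscernible on a set of at least $L^\varepsilon$ blocks, and then so is every other transversal. These blocks form a comb.
\end{proof}

\subsection{Branchings}

Put $Q=\bigcup_{z\in\CZ}Q_z$, and define regular intervals for $\CZ$ and $Q$ as in Section~\ref{sec:toric}. Order $Q$ linearly by letting $\lambda\prec\lambda'$ if $t^{\lambda'-\lambda}$ increases along $I$.

\begin{defn}
A \emph{branching of slope} $\lambda\in Q$ is a pair of nonempty sets $T<S$, together with a function $\tilde z=z(t,x;b)+c't^\lambda$, where $z\in\CZ$ and $c'\in\KK$, and a number $c>0$ such that
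\[ct^\lambda/2\le|y-\tilde z|\le2ct^\lambda\ \text{ on }T,\qquad|y-\tilde z|\le ct^\lambda/M\ \text{ on }S.\]
It is \emph{regular}, or \emph{$\nu$-regular}, if the smallest interval containing $T\cup S$ is so for $b$.
\end{defn}

\begin{claim}\label{claim:branch}
Every comb has blocks $T_s<T_{s'}<T_{s''}$ and subsets $T_j'\subseteq T_j$ with $|T_j'|\ge|T_j|/L$, for $j\in\{s,s',s''\}$, such that $(T_s'\cup T_{s'}',\,T_{s''}')$ is a regular branching.
\end{claim}

\begin{proof}
By overspill it suffices to find a $\nu$-regular one for each $\nu\in\NN$. Let $K$ bound the number of $\nu$-regular intervals needed to cover all but finitely many points of $I$. Let $J$ be the union of the comb, and take $z$ and $b$ from Claim~\ref{claim:cover} with $m=K|Q|+1$.

Intersect the pieces of Claim~\ref{claim:pieces} with the $\nu$-regular intervals, which we may take to be disjoint. Call the resulting sets \emph{parts}. There are at most $M^{C}$ of them, for some $C\in\NN$. A block is \emph{heavy} for a part if the part contains at least a proportion $1/L$ of the block. A part with at most two heavy blocks contains at most a proportion $2/l+1/L$ of $J$, where $l$ is the number of blocks. Since $l$ and $L$ are long, all but an infinitesimal proportion of $J$ lies in parts with at least three heavy blocks.

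So there are $m$ pairwise separated points lying in such parts. Two of them lie in parts $P_1,P_2$ that belong to the same interval and have the same exponent $\lambda$. By separation, the constants $c_1,c_2$ of these parts are nonzero, and their absolute values differ by a factor greater than $3$.

Exchanging $P_1$ and $P_2$ if necessary, we find two heavy blocks $T_s<T_{s'}$ for $P_1$ and a later heavy block $T_{s''}$ for $P_2$. Intersect each block with the corresponding part, and take $c'=c_2$ and $c=|c_1-c_2|$.
\end{proof}

\begin{claim}\label{claim:slope}
In Claim~\ref{claim:branch}, suppose that the sets $T_j'$ are infinite. Suppose also that there is a regular branching $(T,S)$ of slope $\lambda_0$ with $T_s\subseteq T$ and $T_{s'}\cup T_{s''}\subseteq S$. Then the slope $\lambda$ of the new branching satisfies $\lambda\prec\lambda_0$.
\end{claim}

\begin{proof}
Let $\tilde z_0,c_0$ belong to the given branching and $\tilde z,c$ to the new one. Put
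\[w=\tilde z-\tilde z_0=(y-\tilde z_0)-(y-\tilde z).\]
Proposition~\ref{prop:max} applies to $w$ on the smallest interval containing the three sets $T'_j$. Suppose that $\lambda\succeq\lambda_0$, so that $t^{\lambda-\lambda_0}$ is nondecreasing. Let $i$ be a median point of $T'_{s'}$.

If $c_0t^{\lambda_0}\lesssim ct^\lambda$ at $i$, then the same holds at all later points. So $w\asymp ct^\lambda$ on the second half of $T'_{s'}$, while $w\ll ct^\lambda$ on $T'_{s''}$.

Otherwise $ct^\lambda\ll c_0t^{\lambda_0}$ at $i$ and at all earlier points. So $w\asymp c_0t^{\lambda_0}$ on $T'_s$, while $w\ll c_0t^{\lambda_0}$ on the first half of $T'_{s'}$.

Both cases contradict Proposition~\ref{prop:max}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:key}]
Call $\lambda\in Q$ \emph{attained} if there is $C\in\NN$ such that every $J\subseteq I$ with $|J|\ge2^{L^{C+1}}$ contains a regular branching $(T,S)$ of slope $\preceq\lambda$ with $|T|,|S|\ge2^{-L^C}|J|$.

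Apply Claim~\ref{claim:build} to the rule that cuts a set into two halves, and then apply Claim~\ref{claim:branch}. This shows that $Q$ is nonempty and that its largest element is attained.

Let $\lambda$ be the least attained element, with constant $C$. By overspill, there is one infinite $\nu$ for which the branchings in the definition can all be chosen $\nu$-regular. So they can be selected by an internal rule. Apply Claim~\ref{claim:build} to this rule, and then Claims~\ref{claim:branch} and~\ref{claim:slope}. We find that every $J$ with $|J|\ge2^{L^{C'+1}}$ contains a regular branching of slope $\prec\lambda$, with both sets of size at least $2^{-L^{C'}}|J|$.

Since $J=I$ qualifies, $\lambda$ has a predecessor in $Q$. That predecessor is attained, contrary to the choice of $\lambda$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:semilinear}]
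Suppose that no $C$ works, and take an ultraproduct of counterexamples. We obtain an infinite hyperinteger $\gamma$, a hyperinteger $n\ge2$, an instance $E$ of $\phi$, and a sequence of $\twr_{d+1}(n^\gamma)$ points of $\KK^d$. On no $n$-term subsequence is $E$ semilinear of finite complexity.

Put $\gamma_{d+1}=\gamma$, $\gamma_j=\lfloor\sqrt{\gamma_{j+1}}\rfloor$ and $M_j=\twr_j(n^{\gamma_j})$. Then $2^{M_j^C}\le M_{j+1}$ for all $C\in\NN$. A sequence of empty tuples is toric, with $r=0$. Apply Theorem~\ref{thm:key} to the $d$ coordinates in turn, with $M=M_d,\dotsc,M_1$. We get a subsequence $(x_i)_{i\in J}$ with $|J|\ge n^{\gamma_1}$ that is toric for some marking $(t_i)$.

Apply the definition of a toric sequence to the indicator function of $E$, with one argument as the variable and the others as parameters. Replacing the arguments one at a time, we find definable maps $F_1,\dotsc,F_k$ such that
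\[E(x_{i_1},\dotsc,x_{i_k})\leftrightarrow E\bigl(F_1(t_{i_1}),\dotsc,F_k(t_{i_k})\bigr)\]
for all but $O(|J|^{k-1})$ increasing tuples.

By Corollary~\ref{cor:chambers}, away from finitely many walls the right-hand side is determined by finitely many affine inequalities in $\log t_{i_1},\dotsc,\log t_{i_k}$. Each wall has a nonzero exponent in some argument. As $(t_i)$ is a marking, it contains $O(|J|^{k-1})$ of our tuples.

So only $O(|J|^{k-1})$ tuples are exceptional. A random $n$-element subset of $J$ contains on average $O(n^k/|J|)<1$ of them, so some such subset contains none. On it $E$ is semilinear of finite complexity, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C$ from Theorem~\ref{thm:semilinear} and $C'$ from Fact~\ref{fact:jt}. Then
\[R_E(n)\le\twr_{d+1}\bigl(2^{Cn^{C'}}\bigr)=\twr_{d+2}\bigl(Cn^{C'}\bigr),\]
which has the required form.
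\end{proof}

\begin{rem}
By cell decomposition, both theorems also hold for sequences in any definable set of dimension $d$. The height $d+1$ in Theorem~\ref{thm:semilinear} is optimal, by Fact~\ref{fact:jt} and Theorem~\ref{thm:lower}. Our proof gives no explicit value of $C$, and we do not know whether $n^C$ in Theorem~\ref{thm:main} can be replaced by $Cn$ when $d\ge2$.
\end{rem}

\end{document}
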